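\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator*{\hocolim}{hocolim}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\G}{\Gamma}
\newcommand{\wh}{\widehat}

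\title[Flat bundles, lower central series, and arrangements]
{Flat bundles, lower central series, and \\ hyperplane arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
To each flat $\CP^1$-bundle over a finite complex we attach an arrangement of planes in $\C^3$ whose intersection lattice depends only on the base. The group of this arrangement has the same nilpotent quotients as the group attached to the product bundle if and only if the bundle is topologically trivial. Triviality over the $n$-skeleton already makes the two groups agree modulo the $n$-th lower central series term. In this way, every nonzero element of $\pi_n(S^3)$, $n\ge 4$, yields a higher-order analogue of Rybnikov's pair. We conclude that no fixed stage of the nilpotent tower of an arrangement group determines the tower, even together with the intersection lattice and the integral associated graded Lie algebra, and even for arrangements defined over $\Q$.
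\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\label{sect:intro}

\subsection{Motivation}
Let $\A$ be a complex hyperplane arrangement, with intersection lattice $L(\A)$, complement $M(\A)$, and group $G=\pi_1(M(\A))$. Write $\G_1(G)=G$ and $\G_{n+1}(G)=[G,\G_n(G)]$. The lattice determines $G/\G_3(G)$, see \cite{Ryb,MS}. Rybnikov \cite{Ryb} discovered that it does not determine $G/\G_4(G)$. Falk and Randell \cite[Problem 1.2]{FR00} asked for a general invariant behind this example, and for a generalization of the construction.

More lattice-isomorphic arrangements with different groups have been found since \cite{ACGM,AGV,Gue}. The pair in \cite{AGV} is defined over $\Q$. Suciu \cite{Su} recently showed that this pair and Rybnikov's are distinguished by pro-$p$ completions of $G/\G_4(G)$, with $p=2$ and $p=3$, respectively. In all the published examples known to us, the groups already differ modulo $\G_4$.

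Porter and Suciu \cite{PoS} placed Rybnikov's invariant at the bottom of an infinite sequence of obstructions. The $n$-th of these governs the passage from an isomorphism modulo $\G_n$ to one modulo $\G_{n+1}$; see \cite{PoS2,PoS3} for later developments. They also proved that the whole nilpotent tower of a decomposable arrangement is combinatorially determined. This leaves a basic question. Do arrangement groups ever differ for the first time high up in the tower, or is there a stage which, together with the lattice, determines all the others?

We show that there is no such stage, and we identify a source of higher obstructions: the homotopy groups of spheres.

\subsection{Flat bundles and pencils}
Let $X$ be a finite, connected CW-complex. A homomorphism $\rho\colon \pi_1(X)\to\PGL_2(\C)$ defines a flat bundle $E_\rho\to X$ with fiber $\CP^1$. We call $E_\rho$ \emph{trivial} if it is trivial as a topological $\PGL_2(\C)$-bundle. This is much weaker than asking that $\rho$ be the trivial homomorphism $\mathbf 1$.

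We replace $X$ by a simplicial complex and puncture the fiber over each simplex. A punctured projective line is the same thing as a pencil of hyperplanes. We then add hyperplanes that express the parallel transport from a simplex to a face as a composite of two perspectivities. A generic section of the result is an arrangement $\A_\rho$ in $\C^3$, with group $G_\rho$. Neither the lattice $L(\A_\rho)$ nor the graded Lie algebra $\gr(G_\rho)=\bigoplus_n\G_n(G_\rho)/\G_{n+1}(G_\rho)$ depends on $\rho$.

\subsection{The main result}
We prove in Theorem \ref{thm:main} that
\begin{equation}
\label{eq:intro1}
\begin{split}
E_\rho \text{ is trivial}
&\iff G_\rho\cong G_{\mathbf 1}\\
&\iff G_\rho/\G_m(G_\rho)\cong G_{\mathbf 1}/\G_m(G_{\mathbf 1})\ \text{ for all } m.
\end{split}
\end{equation}
The same theorem relates the skeleta of $X$ to the lower central series:
\begin{equation}
\label{eq:intro2}
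E_\rho \text{ is trivial over } X^{(n)}
\ \Longrightarrow\ G_\rho/\G_n(G_\rho)\cong G_{\mathbf 1}/\G_n(G_{\mathbf 1}).
\end{equation}
The isomorphisms in \eqref{eq:intro1} are abstract ones; nothing is assumed about their effect on meridians.

\subsection{Homotopy groups of spheres}
Since $\PGL_2(\C)\simeq \SO(3)$, the higher obstructions to trivializing $E_\rho$ have coefficients in the groups $\pi_n(S^3)$. In Theorem \ref{thm:spheres} we realize every nonzero $\alpha\in\pi_n(S^3)$, $n\ge 4$, by a flat bundle with cyclic holonomy. This gives two complexified real arrangements with the same lattice whose groups agree modulo $\G_n$, but not modulo $\G_m$ for large $m$.

It follows (Theorem \ref{thm:rational}) that for all $n$ and $r$ there are $r$ arrangements over $\Q$ with the same lattice, the same torsion-free Lie algebra $\gr(G)$, and the same quotient $G/\G_n(G)$, whose higher nilpotent quotients are pairwise non-isomorphic. In particular, the extension problem of \cite{PoS} is obstructed for arrangement groups at infinitely many stages.

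The idea that forgetting strands of braids gives rise to homotopy groups of spheres is due to Berrick, Cohen, Wong, and Wu \cite{BCWW}. It motivated our construction, although we do not use their theorems. Our arrangements are not decomposable, and we do not settle the question from \cite{PoS} of whether decomposable arrangement groups are combinatorially determined.

\subsection{Organization of the paper}
There are three parts. The first constructs isomorphisms. Section \ref{sect:flat} converts a trivialization of a flat bundle into a compatible family of mapping classes. Section \ref{sect:arr} defines the arrangements and describes their groups.

The second part goes in the opposite direction. In Section \ref{sect:prop} we extract a diagram of free pro-$p$ groups from the arrangement group, and in Section \ref{sect:recover} we use this diagram to detect triviality of the bundle.

The third part, Section \ref{sect:main}, contains the main theorem and its applications.

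\section{Flat bundles and pure braids}
\label{sect:flat}

In this section we compare the punctured fibers of two flat bundles. Throughout the paper we write $N_n(G)=G/\G_n(G)$. To treat a group together with its nilpotent quotients, we adopt the convention that $\G_\infty(G)=\{1\}$, so that $N_\infty(G)=G$.

\subsection{Markings and matchings}
Let $K$ be a finite simplicial complex, whose simplices we view as nonempty sets of vertices. Let $E$ be a \emph{flat bundle} over $K$, that is, a $\CP^1$-bundle with locally constant transition functions in $\PGL_2(\C)$. The flat sections over a closed simplex $\sigma$ form a projective line $E_\sigma$. We use restriction to identify $E_\sigma$ with $E_\tau$ for $\tau\subset\sigma$, and with the fiber $E_x$ for $x\in|\sigma|$.

Fix disjoint finite sets of labels $I_v$ with $|I_v|\ge 3$, one for each vertex $v$, and put $I_\sigma=\bigcup_{v\in\sigma}I_v$. A \emph{marking} of $E$ is a collection of maps $s\colon I_v\to E_v$ such that the resulting map $s\colon I_\sigma\to E_\sigma$ is injective for every simplex $\sigma$. The markings form a nonempty Zariski open subset of a product of projective lines, and hence a path-connected space.

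Let $(E,s)$ and $(E',s')$ be marked flat bundles with the same labels. Denote by $\cH_\sigma$ the set of isotopy classes of orientation-preserving homeomorphisms $E_\sigma\to E'_\sigma$ taking $s(c)$ to $s'(c)$ for all $c\in I_\sigma$. The pure mapping class group $P_\sigma$ of $(E'_\sigma,s'(I_\sigma))$ acts simply transitively on $\cH_\sigma$. For $\tau\subset\sigma$, forgetting marked points gives maps $\cH_\sigma\to\cH_\tau$ and $P_\sigma\to P_\tau$, written $h\mapsto h|_\tau$. A \emph{matching} over a subcomplex is a family of elements $h_\sigma\in\cH_\sigma$, indexed by its simplices, such that $h_\sigma|_\tau=h_\tau$ whenever $\tau\subset\sigma$.

By isotopy extension, a path of markings of one bundle produces a matching between its endpoints. Thus, for given label sets, the existence of a matching does not depend on $s$ and $s'$.

\subsection{Extending mapping classes}
The first part of the next lemma is a version of Moore's proof that simplicial groups are Kan complexes. The second is a form of the fact that Brunnian braids lie deep in the lower central series; compare \cite{St,CFR}.

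\begin{lemma}
\label{lem:braid}
Let $v$ be a vertex of a simplex $\sigma$.
\begin{enumerate}
\item\label{b1} Let $\mathcal F$ be a set of faces of $\sigma$ containing $v$, such that $v\in\tau'\subset\tau\in\mathcal F$ implies $\tau'\in\mathcal F$. If the elements $h_\tau\in\cH_\tau$, $\tau\in\mathcal F$, are compatible with restriction, then there is $h\in\cH_\sigma$ with $h|_\tau=h_\tau$ for all $\tau\in\mathcal F$.
\item\label{b2} Let $n\ge 2$. If $\beta\in P_\sigma$ restricts trivially to all faces with at most $n$ vertices, then $\beta\in\G_{n-1}(P_\sigma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Place one of the points labeled by $I_v$ at infinity. Number the other marked points from $1$ to $k$, beginning with two points labeled by $I_v$. This identifies $P_\sigma$ with the kernel of the forgetful map of pure braid groups $PB_k\to PB_2$, and $PB_k=P_\sigma\times\Z$.

For $v\in\tau\subset\sigma$, let $\varepsilon_\tau$ be the endomorphism of $PB_k$ that fixes the Artin generator $A_{ij}$ if both strands are labeled by $I_\tau$, and kills it otherwise. It preserves $P_\sigma$, where it is the forgetful map $P_\sigma\to P_\tau$ followed by a section of that map. We may therefore identify $P_\tau$ with $\varepsilon_\tau(P_\sigma)$. Note that $\varepsilon_\tau\varepsilon_{\tau'}=\varepsilon_{\tau\cap\tau'}$.

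\eqref{b1} Pick $h^0\in\cH_\sigma$ and write $h_\tau=\beta_\tau\cdot h^0|_\tau$. Then $\varepsilon_{\tau'}(\beta_\tau)=\beta_{\tau\cap\tau'}$. We need $\beta\in P_\sigma$ with $\varepsilon_\tau(\beta)=\beta_\tau$ for all $\tau\in\mathcal F$. List $\mathcal F$ in order of increasing size, and suppose $\beta$ has this property for the faces preceding $\tau$. Put $\gamma=\varepsilon_\tau(\beta)^{-1}\beta_\tau$. If $\tau'$ precedes $\tau$, then so does $\tau\cap\tau'$, and hence $\varepsilon_{\tau'}(\gamma)=1$. Thus $\beta\gamma$ has the property for $\tau$ and all its predecessors.

\eqref{b2} The Lie algebra $\gr(PB_k)$ is generated by the classes of the $A_{ij}$, and classes with disjoint pairs of indices commute. So $\gr_d(PB_k)$ is spanned by iterated brackets involving at most $d+1$ strands each. If $d\le n-2$, each such bracket is fixed by $\varepsilon_\tau$ for some face $\tau\ni v$ with at most $n$ vertices. The product of the commuting operators $1-\varepsilon_\tau$ over all these faces therefore vanishes on $\gr_d(PB_k)$, and on its summand $\gr_d(P_\sigma)$. If $\beta\in\G_d(P_\sigma)$, this product fixes the class of $\beta$, and so $\beta\in\G_{d+1}(P_\sigma)$. The claim follows by induction on $d$.
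\end{proof}

\subsection{Trivial bundles}
In this subsection $E'$ is the product flat bundle $|K|\times\CP^1$.

\begin{proposition}
\label{prop:matching}
If $E$ is trivial, then a matching over $K$ exists, for every choice of label sets and markings.
\end{proposition}

\begin{proof}
We first prove this for a fine barycentric subdivision $K^*=\sd^r K$, $r\ge1$. Let $f_x\colon E_x\to\CP^1$ be a continuous family of projective isomorphisms. Choose disjoint closed disks $B_0,\dots,B_{\dim K}$ in $\CP^1$, and a contractible open neighborhood $O$ of the identity in $\PGL_2(\C)$ such that the sets $O\cdot B_k$ are disjoint. Take $r$ so large that $f_xf_y^{-1}\in O$ whenever $x$ and $y$ lie in a common simplex of $K^*$.

Each vertex $v$ of $K^*$ is the barycenter of a simplex of $\sd^{r-1}K$, say of dimension $k(v)$. Adjacent vertices have different values of $k$. Choose injections $s'\colon I_v\to B_{k(v)}$, and put $s=f_v^{-1}s'$ on $I_v$. For $v\in\sigma$ and $x\in|\sigma|$ we have $f_xs(I_v)\subset O\cdot B_{k(v)}$, so both $s$ and $s'$ are markings.

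Given $\sigma$, choose $x\in|\sigma|$, and for each $v\in\sigma$ choose a path in $O$ from $f_xf_v^{-1}$ to the identity. Applied to $s'(I_v)$, these paths move the configuration $f_xs(I_\sigma)$ to $s'(I_\sigma)$ without collisions. Extend this motion to an ambient isotopy, and let $h_\sigma$ be $f_x$ followed by its final map. The space of choices is connected, so $h_\sigma\in\cH_\sigma$ is well defined. Taking $x\in|\tau|$ shows that $h_\sigma|_\tau=h_\tau$.

It remains to show that the assertion for $\sd K$ implies the assertion for $K$. Write $\hat\sigma$ for the vertex of $\sd K$ corresponding to $\sigma$. Let $\widetilde K$ be the complex, on the disjoint union of the two vertex sets, whose simplices are the nonempty sets
\[
\tau\cup\{\hat\sigma_1,\dots,\hat\sigma_l\},\qquad
\tau\subseteq\sigma_1\subsetneq\dots\subsetneq\sigma_l,
\]
where $l\ge0$ and $\tau$ is a simplex of $K$ or is empty. It contains both $K$ and $\sd K$. Pull back the two bundles along the natural map $|\widetilde K|\to|K|$, mark them, and take a matching over $\sd K$.

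The simplices outside $\sd K$ fall into pairs $\{\omega,\,\omega\setminus\{\hat\tau\}\}$, where
\[
\omega=\tau\cup\{\hat\tau,\hat\sigma_1,\dots,\hat\sigma_l\},\qquad
\emptyset\ne\tau\subsetneq\sigma_1\subsetneq\dots\subsetneq\sigma_l,\quad l\ge 0.
\]
Adjoin these pairs in the lexicographic order of $(|\tau|,l)$. When $\omega$ is reached, all its faces other than $\omega$ and $\omega\setminus\{\hat\tau\}$ are present, and each of them lies in a proper face containing $\hat\tau$. Lemma \ref{lem:braid}\eqref{b1}, with $v=\hat\tau$, provides $h_\omega$, which we restrict to $\omega\setminus\{\hat\tau\}$. We obtain a matching over $\widetilde K$, and hence over $K$.
\end{proof}

\begin{corollary}
\label{cor:approx}
Let $2\le n\le\infty$. If $E$ is trivial over the $n$-skeleton of $K$, then there are elements $h_\sigma\in\cH_\sigma$ such that
\begin{equation}
\label{eq:approx}
h_\sigma|_\tau\in\G_{n-1}(P_\tau)\cdot h_\tau\qquad\text{for all simplices }\tau\subset\sigma .
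\end{equation}
\end{corollary}

\begin{proof}
For $n=\infty$ this is the proposition. Otherwise, take a matching over the $n$-skeleton. For each larger simplex $\sigma$, pick $v\in\sigma$. By Lemma \ref{lem:braid}\eqref{b1}, some $h_\sigma$ agrees with the matching on all faces that contain $v$ and have at most $n+1$ vertices. It then agrees with the matching on every face with at most $n$ vertices. Now apply Lemma \ref{lem:braid}\eqref{b2} to $h_\sigma|_\tau\circ h_\tau^{-1}$.
\end{proof}

\section{The arrangement of a flat bundle}
\label{sect:arr}

We now turn a marked flat bundle into an arrangement, and express the group of this arrangement in terms of local pieces. From here on, $K$ is connected and has at least one edge.

\subsection{The construction}
\label{subsec:construction}
An \emph{incidence} is a pair $e=(\sigma,\tau)$, where $\tau$ is a face of $\sigma$ of codimension one. The incidences are the edges of a graph on the set of simplices. This graph is bipartite, so it has no triangles.

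Fix an integer $q\ge6$ greater than the number of incidences. Give the $k$-th vertex of $K$ a label set of size $2^kq$. For the $k$-th incidence $e=(\sigma,\tau)$, where $1\le k<q$, fix a set $I_\tau\subset I_e\subset I_\sigma$ with $|I_e|=|I_\tau|+k$, and two distinct labels $a,b\in I_\tau$. We let the \emph{indices} $i,j$ range over both simplices and incidences. By construction,
\begin{equation}
\label{eq:sizes}
\text{the numbers $|I_i|$ are pairwise distinct and at least $6$.}
\end{equation}
These choices are made once, independently of any bundle.

Let $(E,s)$ be a marked flat bundle. Put $C_\sigma=E_\sigma\setminus s(I_\sigma)$ and $C_e=E_\sigma\setminus s(I_e)$, so that
\[
C_\sigma\subset C_e\subset C_\tau\qquad\text{for } e=(\sigma,\tau).
\]
The groups $F_i=\pi_1(C_i)$ are free, and these inclusions induce epimorphisms.

For each simplex $\sigma$, write $E_\sigma=\mathbb P(V_\sigma)$ with $\dim V_\sigma=2$, and let $V=\bigoplus_\sigma V_\sigma$. The points $s(I_\sigma)$ are lines in $V_\sigma$. Their preimages in $V$ form a pencil of hyperplanes, $\cP_\sigma$.

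For $e=(\sigma,\tau)$, choose a projective coordinate $t$ on $E_\sigma=E_\tau$ that equals $\infty$ at $s(a)$ and $0$ at $s(b)$. Let $t_c$ be its value at $s(c)$. Choose linear coordinates $(x,y)$ on $V_\sigma$ and $(x',y')$ on $V_\tau$ in which $t$ is given by $y/x$ and $y'/x'$, respectively. The \emph{bridges} of $e$ are the hyperplanes
\begin{equation}
\label{eq:bridges}
y=y',\qquad x=x',\qquad y'=t_cx\quad (c\in I_e\setminus\{a,b\}).
\end{equation}
Those of the last kind, together with $x=0$ and $y'=0$, form a pencil $\cP_e$ of $|I_e|$ hyperplanes.

Let $\B$ be the arrangement in $V$ consisting of all the pencils $\cP_\sigma$ and all the bridges. Write $M$ for its complement and $G=\pi_1(M)$. Finally, let $\A=\A(E,s)$ be the restriction of $\B$ to a generic $3$-dimensional subspace of $V$. By the Zariski--Lefschetz theorem \cite{HL}, $\pi_1(M(\A))=G$. If the holonomy of $E$ lies in $\PGL_2(\Bbbk)$ for a subfield $\Bbbk\subset\C$, then the marking, the coordinates, and the subspace can all be chosen over $\Bbbk$.

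\subsection{The intersection lattice}
For $e=(\sigma,\tau)$, let $\B_e$ consist of $\cP_\sigma$, $\cP_\tau$, and the bridges of $e$.

\begin{lemma}
\label{lem:lattice}
Three distinct hyperplanes of $\B$ meet in codimension two if and only if they lie in one pencil $\cP_i$, or are defined, in the coordinates of some incidence $e$, by one of the triples
\begin{gather*}
\{x,\,x',\,x-x'\},\qquad
\{y-t_cx,\ y'-t_cx,\ y-y'\}\quad (c\in I_e\setminus\{a\}),\\
\{y'-t_cx,\ y'-t_cx',\ x-x'\}\quad (c\in I_\tau\setminus\{a,b\}).
\end{gather*}
In particular, $L(\A)$ does not depend on $(E,s)$.
\end{lemma}

\begin{proof}
Each defining form involves at most two summands of $V$. In a dependent triple, a summand involved in one form is involved in at least two. So either the triple involves at most two summands, or the supports of its forms are the sides of a triangle. The incidence graph has no triangles, and hence the triple lies in some $\B_e$.

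Now repeat the argument with the four coordinates $x,y,x',y'$ in place of the summands. Triples involving two coordinates lie in one of the three pencils, or equal $\{x,x',x-x'\}$ or $\{y,y',y-y'\}$. The possible triangles are $\{x,y,y'\}$ and $\{x,x',y'\}$. In either case the three forms are dependent exactly when the two coefficients $t_c$ that occur are equal, that is, when their labels agree.
\end{proof}

\subsection{Localized sub-arrangements}
Let $M_\sigma\subset V_\sigma$ and $M_e\subset V_\sigma\oplus V_\tau$ be the complements of $\cP_\sigma$ and $\B_e$, with fundamental groups $G_\sigma\cong F_\sigma\times\Z$ and $G_e$. The functions $x$, $z_1=y/x$, $z_2=y'/x$, and $z_3=y'/x'$ give an identification
\begin{equation}
\label{eq:Me}
M_e=\C^*\times\{(z_1,z_2,z_3)\in C_\sigma\times C_e\times C_\tau \mid z_1\ne z_2,\ z_2\ne z_3\}.
\end{equation}
Forgetting $x'$, $y'$, and $y$ in turn shows that $\B_e$ is fiber-type. By Falk and Randell \cite{FR85,FR88}, $G_e$ is residually nilpotent and $\gr(G_e)$ is torsion-free.

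Recall that deleting hyperplanes from an arrangement induces an epimorphism of groups, whose kernel is normally generated by the meridians of the deleted hyperplanes. Let $j_e\colon G\to G_e$ be the map induced by projection. Put $R_e=\ker(G_e\to G_\sigma\times G_\tau)$, and let $\widetilde R_e\subset G$ be the normal closure of the meridians of the bridges of $e$. The section in the next lemma is the usual one for a localization, as in \cite{DSY}.

\begin{lemma}
\label{lem:normal}
The map $j_e$ has a section $r_e$ with $r_e(R_e)=\widetilde R_e$.
\end{lemma}

\begin{proof}
The assertion does not depend on the basepoint. Write $V=W\oplus Y$, where $W=V_\sigma\oplus V_\tau$ and $Y$ is the sum of the other summands. Each $H\in\B\setminus\B_e$ has an equation $\mu_H=\lambda_H$, with $0\ne\mu_H\in Y^*$ and $\lambda_H\in W^*$. Choose a generic affine line $\ell\subset Y$, with coordinate $w$. After scaling its equation, $H$ meets $W\times\ell$ in the set
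\[
w=c_H+\lambda_H(\xi),\qquad \xi\in W,
\]
and $c_H=c_{H'}$ only if $\mu_H=\mu_{H'}$.

Suppose $H\ne H'$ and $c_H=c_{H'}$. Then the nonzero form $\lambda_H-\lambda_{H'}$ involves only one of $V_\sigma$ and $V_\tau$. Indeed, each of $\lambda_H$ and $\lambda_{H'}$ involves at most one of these summands. If they involved different ones, the simplex supporting $\mu_H$ would form a triangle with $\sigma$ and $\tau$.

Enlarge $\cP_\sigma$ and $\cP_\tau$ by the kernels of all these differences, and denote the resulting spaces and groups by a superscript $+$. The map $R_e^+\to R_e$ is onto. To see this, lift an element of $R_e$ to $G_e^+$. Its image in $G_\sigma^+\times G_\tau^+$ is a product of conjugates of new meridians and their inverses, so we can correct the lift by such a product in $G_e^+$.

Let $D\subset W$ be a product of balls about the origins of $V_\sigma$ and $V_\tau$. Take it so small that, for $\xi\in D$, the points $c_H+\lambda_H(\xi)$ with different $c_H$ remain distinct. Let $w_0$ exceed all their absolute values. The space
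\[
T=\{(\xi,w)\in M\cap (D\times\ell)\mid \xi\in M_e^+\}
\]
is a bundle of punctured lines over $D\cap M_e^+\simeq M_e^+$, with section $w=w_0$. The bundle and the section extend over $D\cap(M_\sigma^+\times M_\tau^+)$. Hence $\pi_1(T)$ is a semidirect product of a free group with $G_e^+$, in which $R_e^+$ acts trivially on the free group. In particular, $R_e^+$ is normal in $\pi_1(T)$.

Next, $\pi_1(T)\to G$ is onto. For generic $\xi_0,\xi_1\in W$ and small $\delta>0$, the line $w\mapsto(\delta\xi_0+\delta w\xi_1,\,w)$ meets the hyperplanes of $\B^+$ in distinct points, which stay bounded as $\delta\to0$. Thus a large disk in this line, punctured at these points, lies in $T$. By Zariski's theorem its fundamental group maps onto $G$.

The map $\xi\mapsto(\xi,w_0)$ from $D\cap M_e$ to $M$ induces a section $r_e$ of $j_e$. The subgroup $r_e(R_e)$ is the image of $R_e^+$, so it is normal in $G$. It is generated by meridians of bridges of $e$, and contains one for each bridge. Hence it equals $\widetilde R_e$.
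\end{proof}

\subsection{Nilpotent quotients}
The next result is in the spirit of the decompositions of Papadima--Suciu \cite{PaS} and Cohen--Falk--Randell \cite{CFR}, with the $\B_e$ playing the role of the rank $2$ localizations.

\begin{proposition}
\label{prop:limit}
For $2\le n\le\infty$, the projections identify $N_n(G)$ with the group of families $(g_i)\in\prod_iN_n(G_i)$ such that $g_e$ maps to $(g_\sigma,g_\tau)$ for every incidence $e=(\sigma,\tau)$.
\end{proposition}

\begin{proof}
The map $G\to\prod_\sigma G_\sigma$ is onto, and its kernel is the product of the normal subgroups $\widetilde R_e$. Moreover, $j_{e'}(\widetilde R_e)=1$ for $e'\ne e$.

To realize a given family, we may assume that all $g_\sigma$ are trivial. Each $g_e$ then lifts to some $k_e\in R_e$, and $\prod_er_e(k_e)$ maps to the family.

Now suppose $g\in G$ maps to the trivial family. Multiplying by an element of $\G_n(G)$, we may assume that $g$ dies in $\prod_\sigma G_\sigma$. By Lemma \ref{lem:normal}, $g=\prod_er_e(k_e)$ with $k_e\in R_e$. Then $k_e=j_e(g)\in\G_n(G_e)$, and so $g\in\G_n(G)$.
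\end{proof}

Let $(E',s')$ be a second marked flat bundle over $K$. We denote its spaces and groups by primes.

\begin{proposition}
\label{prop:iso}
The group $G$ is residually nilpotent, $\gr(G)$ is torsion-free, and $\gr(G)\cong\gr(G')$. If $2\le n\le\infty$ and there are $h_\sigma\in\cH_\sigma$ satisfying \eqref{eq:approx}, then there is an isomorphism $N_n(G)\cong N_n(G')$ preserving the homology classes of the meridians.
\end{proposition}

\begin{proof}
Start with arbitrary elements $h_\sigma\in\cH_\sigma$. For $e=(\sigma,\tau)$, write a representative $h$ of $h_\sigma$ in the projective coordinates attached to $e$. It fixes $0$ and $\infty$. By \eqref{eq:Me}, the formula
\[
(x,z_1,z_2,z_3)\mapsto(x,h(z_1),h(z_2),h(z_3))
\]
defines a homeomorphism $M_e\to M'_e$. Let $\psi_e\colon G_e\to G'_e$ be an induced isomorphism.

Each defining form of $\B_e$ is a constant times a Laurent monomial in $x$, the $z_k-t_c$, $z_1-z_2$, and $z_2-z_3$, with exponents depending only on the labels. Since $h$ is isotopic to the identity of $\C$, the functions $h(z)-h(z')$ and $z-z'$ are homotopic as maps $\{z\ne z'\}\to\C^*$. So the homeomorphism matches the classes in $H^1$ of corresponding defining forms. Dually, $\psi_e$ preserves the classes of the meridians.

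By Proposition \ref{prop:limit}, $G$ embeds in $\prod_eG_e$ and $\gr(G)$ embeds in $\prod_e\gr(G_e)$. The image of $\gr(G)$ is the Lie subalgebra generated by the classes of the meridians. This proves the first sentence.

Now assume \eqref{eq:approx}. Choose isomorphisms $\eta_\sigma\colon N_n(F_\sigma)\to N_n(F'_\sigma)$ induced by the $h_\sigma$. The group $N_n(G_\sigma)$ is the fiber product of $N_n(F_\sigma)$ and $H_1(M_\sigma)=\Z^{I_\sigma}$ over $H_1(C_\sigma)$. Thus $\eta_\sigma$ and the identity of $\Z^{I_\sigma}$ define an isomorphism $\psi_\sigma\colon N_n(G_\sigma)\to N_n(G'_\sigma)$.

The group $P_\tau$ acts on $F'_\tau$ by outer automorphisms that are trivial on the abelianization. By Andreadakis' inclusion \cite{An}, $\G_{n-1}(P_\tau)$ acts on $N_n(F'_\tau)$ by inner automorphisms. Hence $N_n(\psi_e)$ covers $\eta_\sigma\times\eta_\tau$ up to conjugation. Since $G'_e\to F'_\sigma\times F'_\tau$ is onto, we may compose $\psi_e$ with an inner automorphism so that it covers $\eta_\sigma\times\eta_\tau$ exactly. As it preserves the classes of the meridians, it then covers $\psi_\sigma\times\psi_\tau$. Proposition \ref{prop:limit} completes the proof.
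\end{proof}

\section{Pencils and pro-$p$ completions}
\label{sect:prop}

The goal of this section is to show that the pro-$p$ completion of $G$ remembers the completed groups $F_i$ and the maps between them.

\subsection{The setup}
Fix a prime $p$, and write $\wh H$ for the pro-$p$ completion of a finitely generated group $H$. Put $\Phi_0H=H$ and $\Phi_{m+1}H=(\Phi_mH)^p[\Phi_mH,\Phi_mH]$. The finite $p$-groups $H/\Phi_mH$ are characteristic quotients of $\wh H$, with inverse limit $\wh H$. We use the following standard facts; see \cite{RZ,SeGC}.
\begin{enumerate}
\item[(P1)] The map $H^k(\wh H;\F_p)\to H^k(H;\F_p)$ from continuous cohomology is bijective for $k\le1$ and injective for $k=2$. It is bijective for all $k$ if $H$ is free or a product of two free groups.
\item[(P2)] A non-abelian free pro-$p$ group has trivial center, and its non-trivial, finitely generated, closed normal subgroups are open.
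\end{enumerate}

We also need the structure of the first resonance variety of an arrangement \cite{LY,FY,PY}. Call a subspace of $H^1(M;\C)$ \emph{isotropic} if all cup products of its elements vanish.
\begin{enumerate}
\item[(R)] The union of the isotropic subspaces of dimension at least $2$ is a finite union of isotropic subspaces, its components, which meet pairwise in $0$. Each rank $2$ flat lying on $k\ge3$ hyperplanes gives a component of dimension $k-1$, pulled back from the corresponding punctured line. All other components have dimension at most $4$.
\end{enumerate}

For the rest of this section, we assume given an isomorphism $\phi\colon\wh G\to\wh G'$.

\subsection{Recovering the free quotients}
Each pencil $\cP_i$ defines a map $M\to C_i$. This is a surjective submersion with connected fibers. By \cite[Lemma 1.5]{No}, the induced map $\pi_i\colon G\to F_i$ is onto, and its kernel is the image of the group of a generic fiber. In particular, the kernel is finitely generated. We keep the notation $\pi_i$ for the completed map.

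Using degree $2$ data to constrain isomorphisms goes back to \cite{Ryb,ACCM}. The use of (P2) below is familiar from anabelian geometry \cite{MT}.

\begin{lemma}
\label{lem:pencils}
For every index $i$ there is an isomorphism $\phi_i\colon\wh F_i\to\wh F'_i$ such that $\pi'_i\phi=\phi_i\pi_i$.
\end{lemma}

\begin{proof}
The space $H^1(M;\Q_p)$ consists of the continuous homomorphisms $\wh G\to\Q_p$. A cup product $u\cup u'$ vanishes if and only if the functional $u\wedge u'$ factors through the bracket $\bigwedge^2\gr_1(G)\otimes\Z_p\to\gr_2(G)\otimes\Z_p$. This bracket is determined by $\wh G$, so $\phi^*$ preserves isotropic subspaces.

Embed $\Q_p$ in $\C$. By (R), Lemma \ref{lem:lattice}, and \eqref{eq:sizes}, the maximal isotropic subspaces of dimension at least $5$ are exactly the spaces $A_i=\pi_i^*H^1(C_i;\Q_p)$. Their dimensions $|I_i|-1$ are distinct. Hence $\phi^*(A'_i)=A_i$.

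It follows that every continuous homomorphism $\wh F'_i\to\Q_p$ kills the subgroup $\pi'_i\phi(\ker\pi_i)$. This subgroup is thus closed, normal, finitely generated, and of infinite index. By (P2) it is trivial. The same argument applies to $\phi^{-1}$, and so $\phi(\ker\pi_i)=\ker\pi'_i$.
\end{proof}

\subsection{Recovering the maps between them}
For $\tau\subset\sigma$, let $\iota\colon\wh F_\sigma\to\wh F_\tau$ be an epimorphism induced by the inclusion $C_\sigma\subset C_\tau$. It is well defined up to conjugation.

\begin{proposition}
\label{prop:maps}
For all simplices $\tau\subset\sigma$, the maps $\phi_\tau\iota$ and $\iota'\phi_\sigma$ differ by an inner automorphism of $\wh F'_\tau$.
\end{proposition}

\begin{proof}
It suffices to prove the analogous statement for the inclusions $C_i\subset C_j$, where $e=(\sigma,\tau)$ is an incidence and $(i,j)$ is $(\sigma,e)$ or $(e,\tau)$. Put $\Pi=F_i\times F_j$, let $\Lambda\subset\Pi$ be the graph of $F_i\to F_j$, and let $J$ be the kernel of $(\pi_i,\pi_j)\colon G\to\Pi$.

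We first compute $H_1(J)$. Use $x,y,y'$ as coordinates on $\C^3$ in the first case, and $x,x',y'$ in the second. The hyperplanes of $\B$ whose forms lie in the span of these three forms are those of $\cP_i\cup\cP_j$ and one more, $y=y'$ or $x=x'$. Send the line common to $\cP_i$ and $\cP_j$ to infinity. Then $M(\A)=\C^*\times U$, where $U$ is the complement in $C_i\times C_j\subset\C^2$ of the diagonal and of some further lines. In particular, $G\to\Pi$ is onto.

The fundamental group of the diagonal has image $\Lambda$ in $\Pi$, up to conjugacy. Each further line meets the lines of $\cP_i\cup\cP_j$ in distinct points. So the fundamental group of its intersection with $C_i\times C_j$ maps onto $\Pi$: the normal closure of the loops around the punctures coming from one factor maps onto that factor, and trivially to the other.

Now $J=\Z\times\pi_1(\widetilde U)$, where $\widetilde U$ is the preimage of $U$ in the universal cover of $C_i\times C_j$. This cover is homeomorphic to $\R^4$, and $\widetilde U$ is the complement of a closed analytic curve in it. By Alexander duality, $H_1(\widetilde U)$ is free on the meridians of the irreducible components of that curve. Hence, as $\Pi$-modules,
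\begin{equation}
\label{eq:H1J}
H_1(J)\cong\Z[\Pi/\Lambda]\oplus\Z^r,\qquad r=|\B|-|\cP_i\cup\cP_j|,
\end{equation}
with trivial action on the second summand.

Next we pass to finite quotients. Let $\Omega=\Phi_mF_i\times\Phi_mF_j$ and $Q=\Pi/\Omega$. Let $\Lambda_Q$ be the image of $\Lambda$ in $Q$, and let $H$ be the preimage of $\Omega$ in $G$. With coefficients in $\F_p$, there is an exact sequence
\[
H^1(\Omega)\to H^1(H)\to H^1(J)^\Omega\to H^2(\Omega)\to H^2(H).
\]
The closures of $H$ in $\wh G$ and of $\Omega$ in $\wh\Pi$ are their pro-$p$ completions, as they are normal of $p$-power index. So there is a similar sequence for $\wh H\to\wh\Omega$, whose kernel is $\bar J=\ker(\wh G\to\wh\Pi)$. By (P1), the Five Lemma, and \eqref{eq:H1J}, we have isomorphisms of $Q$-modules
\[
H^1(\bar J)^{\wh\Omega}\cong H^1(J)^\Omega\cong\F_p[Q/\Lambda_Q]\oplus\F_p^r .
\]

Identify $\wh\Pi$ with $\wh\Pi'$, and hence $Q$ with $Q'$, by means of $\phi_i\times\phi_j$. The module on the left is preserved by $\phi$. By the Krull--Schmidt theorem,
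\[
\F_p[Q/\Lambda_Q]\cong\F_p[Q/\Lambda'_Q].
\]
The image of the identity coset is a $\Lambda_Q$-invariant generator of $\F_p[Q/\Lambda'_Q]$, so its coefficients have nonzero sum. Since $\Lambda_Q$ is a $p$-group, it must fix a point of $Q/\Lambda'_Q$. The two subgroups have the same index, and are therefore conjugate.

This holds for all $m$. By compactness, the closures of $\Lambda$ and $\Lambda'$ are conjugate. Under our identification, these closures are the graphs of $\phi_j\iota\phi_i^{-1}$ and $\iota'$. Homomorphisms with conjugate graphs differ by an inner automorphism of the target, and we are done.
\end{proof}

\section{From free groups to sphere bundles}
\label{sect:recover}

We now glue the punctured fibers back together. Call a connected simplicial complex \emph{thick} if the link of each vertex is nonempty and contractible. We fix a thick subcomplex $K_0\subset K$. In this section, simplices are those of $K_0$, and $E$ and $E'$ denote the total spaces over $K_0$. The groups $G$ and $G'$ are still those built from all of $K$.

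\subsection{Homotopy colimits}
View the simplices as the objects of a category, with one arrow $\sigma\to\tau$ for each inclusion $\tau\subseteq\sigma$. Then $E=\hocolim_\sigma E_\sigma$. Put $E^\circ=\hocolim_\sigma C_\sigma$.

\begin{lemma}
\label{lem:hocolim}
The natural map $E^\circ\to E$ is a homology isomorphism. Its restriction over a closed edge of $K_0$ is a homotopy equivalence.
\end{lemma}

\begin{proof}
The homology of the pair $(E_\sigma,C_\sigma)$ is $\Z^{I_\sigma}$, concentrated in degree $2$. As a functor of $\sigma$, it is a direct sum of functors, one for each vertex $v$ and label in $I_v$, with value $\Z$ on the simplices containing $v$ and $0$ on the others. The homology of our category with coefficients in such a functor is that of $K_0$ relative to the subcomplex of simplices not containing $v$. This vanishes, because the link of $v$ is contractible. The spectral sequence of a homotopy colimit \cite[Ch.~XII]{BK} gives the first claim.

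Over an edge $\sigma=\{v,w\}$, the space $E^\circ$ is the homotopy pushout of $C_v\leftarrow C_\sigma\to C_w$. The open sets $C_v$ and $C_w$ cover $E_\sigma$ and intersect in $C_\sigma$, which gives the second claim.
\end{proof}

Call a space \emph{$p$-finite} if it is obtained from a point by finitely many principal fibrations with fibers $K(\F_p,k)$. Proposition \ref{prop:maps} gives commutativity only up to conjugation. This is enough because free groups have no center, as in the theory of centric diagrams of Dwyer and Kan \cite{DK}.

\begin{proposition}
\label{prop:pfinite}
If $\wh G\cong\wh G'$, then there are bijections $[E,Z]\cong[E',Z]$, natural in the $p$-finite space $Z$. For $Z=K(\F_p,2)$, they match the classes that are nonzero on a fiber.
\end{proposition}

\begin{proof}
Let $\cC$ be the category whose objects are the simplices, and whose morphisms $\sigma\to\tau$, for $\tau\subseteq\sigma$, are the conjugates of the epimorphism $F_\sigma\to F_\tau$. As $F_\tau$ is centerless, it acts simply transitively on this set. So the morphisms correspond to the homotopy classes of paths in $C_\tau$ between the two basepoints. In other words, $\cC$ is equivalent to the Grothendieck construction on the fundamental groupoids of the $C_\sigma$. These spaces are aspherical, and so $B\cC\simeq E^\circ$ by Thomason's theorem \cite{Th}.

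Let $\cC_m$ be the category obtained by dividing each set $\cC(\sigma,\tau)$ by the action of $\Phi_mF_\tau$. In the same way, $B\cC_m$ is a homotopy colimit of spaces $K(F_\sigma/\Phi_mF_\sigma,1)$. By (P1) and the spectral sequences of these finite homotopy colimits,
\begin{equation}
\label{eq:colim}
\varinjlim_m H^*(B\cC_m;\F_p)\cong H^*(B\cC;\F_p).
\end{equation}
Thus the map
\[
\hocolim_m\Map(B\cC_m,Z)\to\Map(B\cC,Z)
\]
is a weak equivalence for $Z=K(\F_p,k)$. Sequential homotopy colimits commute with homotopy fibers, so the same is true for every $p$-finite $Z$. Together with Lemma \ref{lem:hocolim}, this gives $[E,Z]\cong\varinjlim_m[B\cC_m,Z]$.

Define $\wh\cC$ like $\cC$, using the groups $\wh F_\sigma$. These are also centerless, so $\cC_m$ is equally the quotient of $\wh\cC$ by the closures of the groups $\Phi_mF_\tau$. By Proposition \ref{prop:maps}, the rule $f\mapsto\phi_\tau f\phi_\sigma^{-1}$ is an isomorphism $\wh\cC\to\wh\cC'$. It induces isomorphisms $\cC_m\cong\cC'_m$ that are compatible as $m$ varies and fix all objects. This gives the bijections.

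Finally, \eqref{eq:colim} also holds for the full subcategories on the three faces of an edge. By Lemma \ref{lem:hocolim}, restricting a class to these subcategories amounts to restricting it to a fiber. The last claim follows.
\end{proof}

\subsection{A triviality criterion}
Write $Y_p$ for the $p$-completion of a simply connected space $Y$ of finite type \cite{BK}. The map $Y\to Y_p$ is a mod $p$ homology isomorphism, and every mod $p$ homology isomorphism induces a bijection on $[-,Y_p]$. The space $S^2_p$ is the limit of a tower of fibrations of $p$-finite spaces, starting with $K(\F_p,2)$. We also use Sullivan's Hasse principle \cite[Theorem 3.2]{Sul}: a map from a finite complex to $Y$ is null-homotopic if it becomes so in $Y_p$ for every prime $p$.

\begin{theorem}
\label{thm:detect}
Suppose $G$ and $G'$ have isomorphic pro-$p$ completions for every prime $p$. If $E'$ is trivial over the thick subcomplex $K_0$, then so is $E$.
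\end{theorem}

\begin{proof}
Write $X=|K_0|$ and $\pi\colon E\to X$. Reduce the structure group of $E$ to $\SO(3)$, and let $\kappa\colon X\to B\SO(3)$ be the classifying map. It suffices to show that $\kappa_p\colon X\to B\SO(3)_p$ is null-homotopic for each $p$.

A trivialization of $E'$ gives a map $E'\to S^2_p$, and hence compatible maps to the stages of the tower for $S^2_p$. Transfer these to $E$ by Proposition \ref{prop:pfinite}, and lift to the limit. We obtain a map $f\colon E\to S^2_p$ whose restriction to a fiber is nonzero on $H^2(-;\F_p)$. This restriction is then a mod $p$ homology isomorphism. By the Serre spectral sequence, so is
\[
(\pi,f)\colon E\to X\times S^2_p .
\]
Choose $u_0\in H^2(S^2_p;\Z_p)$ so that $u=f^*u_0$ has degree $1$ on the fibers. Since $H^4(S^2_p;\Z_p)=0$, we have $u^2=0$.

We claim that the Euler class $\chi\in H^2(E;\Z_p)$ of the vertical tangent bundle equals $2u$. Let $u_1,u_2$ be the two pullbacks of $u$ to $E\times_XE$. By the Leray--Hirsch theorem, the cohomology of this space is free over $H^*(X;\Z_p)$ on $1,u_1,u_2,u_1u_2$. The class dual to the fiberwise diagonal has the form $\delta=u_1+u_2+c$, with $c\in H^2(X;\Z_p)$. As $u_1-u_2$ vanishes on the diagonal,
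\[
0=(u_1-u_2)\,\delta=cu_1-cu_2 .
\]
Hence $c=0$. Restricting $\delta$ to the diagonal gives $\chi=2u$.

The oriented $3$-plane bundle classified by $\kappa$ pulls back on $E$ to the sum of the vertical tangent bundle and a trivial line bundle. Therefore $\kappa_p\pi\simeq\nu\chi$, where $\nu\colon K(\Z_p,2)=B\SO(2)_p\to B\SO(3)_p$ is the standard map. By the claim, the two maps
\[
\kappa_p\circ\mathrm{pr}_1,\quad \nu\circ(2u_0)\circ\mathrm{pr}_2\ \colon\ X\times S^2_p\to B\SO(3)_p
\]
become homotopic after composing with $(\pi,f)$. So they are homotopic. Restricting to $X\times\{\mathrm{pt}\}$ shows that $\kappa_p$ is null-homotopic.
\end{proof}

\section{Nilpotent quotients and homotopy groups of spheres}
\label{sect:main}

We now combine the two halves of the argument, and apply the result to bundles whose first obstruction to triviality has high degree.

\subsection{Statement and proof of the main theorem}
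The \emph{double} of a connected simplicial complex has two vertices $(v,1)$ and $(v,2)$ for each vertex $v$. Its simplices are the sets that project onto simplices. The double retracts to the original complex by a straight-line homotopy. It is thick, since the link of $(v,1)$ is a cone with apex $(v,2)$, and vice versa.

\begin{theorem}
\label{thm:main}
Let $X$ be a finite, connected CW-complex. To each homomorphism $\rho\colon\pi_1(X)\to\PGL_2(\C)$ one can assign a central arrangement $\A_\rho$ in $\C^3$, with group $G_\rho$, so that the following hold.
\begin{enumerate}
\item\label{m1} The lattice $L(\A_\rho)$ and the graded Lie algebra $\gr(G_\rho)$ do not depend on $\rho$. Moreover, $\gr(G_\rho)$ is torsion-free and $G_\rho$ is residually nilpotent.
\item\label{m2} If $n\ge2$ and $E_\rho$ is trivial over the $n$-skeleton of $X$, then
\[
G_\rho/\G_n(G_\rho)\cong G_{\mathbf 1}/\G_n(G_{\mathbf 1}).
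\]
\item\label{m3} The following conditions are equivalent:
\begin{enumerate}
\item the bundle $E_\rho$ is trivial;
\item $G_\rho\cong G_{\mathbf 1}$;
\item $G_\rho/\G_m(G_\rho)\cong G_{\mathbf 1}/\G_m(G_{\mathbf 1})$ for all $m$;
\item $G_\rho$ and $G_{\mathbf 1}$ have isomorphic profinite completions;
\item $G_\rho$ and $G_{\mathbf 1}$ have isomorphic pro-$p$ completions for all primes $p$.
\end{enumerate}
\end{enumerate}
If $\rho$ takes values in $\PGL_2(\Bbbk)$ for a subfield $\Bbbk\subset\C$, then $\A_\rho$ can be defined over $\Bbbk$.
\end{theorem}

\begin{proof}
Let $K$ be the double of a finite simplicial complex homotopy equivalent to $X$, and choose a cellular homotopy equivalence $|K|\to X$. Pull back $E_\rho$ to $K$, mark it, and let $\A_\rho$ be the arrangement from \S\ref{subsec:construction}. Its field of definition was discussed there.

Part \eqref{m1} follows from Lemma \ref{lem:lattice} and Proposition \ref{prop:iso}. Corollary \ref{cor:approx} and Proposition \ref{prop:iso} give part \eqref{m2}, and also, with $n=\infty$, the implication (a)$\Rightarrow$(b).

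Clearly (b) implies (c) and (d). Either of these implies that the two groups have the same finite $p$-quotients. Finitely generated pro-$p$ groups are determined by their finite quotients \cite{RZ}, so (e) follows. Finally, (e)$\Rightarrow$(a) is Theorem \ref{thm:detect} with $K_0=K$.
\end{proof}

\subsection{Attaching a cell to a lens space}
Let $n\ge4$ and $0\ne\alpha\in\pi_n(S^3)$. This group is finite; choose a prime $p$ dividing the order of $\alpha$. Let $\Theta\subset\SO(3)\subset\PGL_2(\C)$ be cyclic of order $p$. The quotient $\SO(3)/\Theta$ is a lens space, whose universal cover $\theta\colon S^3\to\SO(3)/\Theta$ has degree $2p$. Put
\[
X_\alpha=\SO(3)/\Theta\ \cup_{\theta\alpha}\ D^{n+1}.
\]
The cover $\SO(3)\to\SO(3)/\Theta$ extends to a regular $\Theta$-cover $\widetilde X_\alpha\to X_\alpha$. Let $\rho_\alpha\colon\pi_1(X_\alpha)\to\Theta$ be its monodromy.

\begin{lemma}
\label{lem:lens}
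The bundle $E_{\rho_\alpha}$ is trivial over the $n$-skeleton of $X_\alpha$, but not over $X_\alpha$.
\end{lemma}

\begin{proof}
The bundle is trivial over a subcomplex if and only if the preimage of that subcomplex in $\widetilde X_\alpha$ admits a $\Theta$-equivariant map to $\SO(3)$, where $\Theta$ acts by right multiplication. The $n$-skeleton is $\SO(3)/\Theta$, and there the identity is such a map.

Suppose $f\colon\widetilde X_\alpha\to\SO(3)$ is equivariant. Then $g\mapsto f(g)g^{-1}$ descends to a map $u\colon\SO(3)/\Theta\to\SO(3)$. Let $\varpi\colon S^3\to\SO(3)$ be the double cover. The map $u\theta$ lifts to a self-map $\tilde u$ of $S^3$ of degree $p\deg u$. So $f\varpi$ lifts to the pointwise product $\tilde u\cdot\mathrm{id}$, which has degree $d=1+p\deg u$. This lift is homotopic to the $d$-th power map of the group $S^3$, and hence multiplies $\pi_n(S^3)$ by $d$.

On the other hand, $\varpi\alpha$ is null-homotopic in $\widetilde X_\alpha$. Thus $d\alpha=0$, which is impossible since $p\nmid d$.
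\end{proof}

\begin{theorem}
\label{thm:spheres}
Let $n\ge4$. Each nonzero $\alpha\in\pi_n(S^3)$ gives rise to two complexified real arrangements in $\C^3$, with isomorphic intersection lattices, whose groups $G$ and $G'$ satisfy
\[
\gr(G)\cong\gr(G')\quad\text{and}\quad G/\G_n(G)\cong G'/\G_n(G'),
\]
while $G/\G_m(G)\not\cong G'/\G_m(G')$ for all sufficiently large $m$. If $\alpha$ has even order, both arrangements can be defined over $\Q$.
\end{theorem}

\begin{proof}
The group $\Theta$ is conjugate to a subgroup of $\PGL_2(\R)$. For $p=2$ it is conjugate to the group generated by $z\mapsto-z$. Apply Theorem \ref{thm:main} and Lemma \ref{lem:lens} to $\rho_\alpha$ and $\mathbf 1$. Some nilpotent quotients of the two groups are not isomorphic, and then neither are any later ones.
\end{proof}

\subsection{Arrangements over the rationals}
We can now answer the question raised in the introduction.

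\begin{theorem}
\label{thm:rational}
For all $n\ge2$ and $r\ge2$, there are central arrangements $\A_1,\dots,\A_r$ in $\C^3$, defined over $\Q$, with residually nilpotent groups $G_1,\dots,G_r$, such that:
\begin{enumerate}
\item the lattices $L(\A_k)$ are all isomorphic;
\item the graded Lie algebras $\gr(G_k)$ are torsion-free and all isomorphic;
\item the groups $G_k/\G_n(G_k)$ are all isomorphic;
\item for all sufficiently large $m$, the groups $G_k/\G_m(G_k)$ are pairwise non-isomorphic.
\end{enumerate}
\end{theorem}

\begin{proof}
By Serre \cite{Se}, infinitely many of the groups $\pi_n(S^3)$ have even order. After increasing $n$, we may choose $\alpha\in\pi_n(S^3)$ of order $2$, and conjugate $\rho_\alpha$ into $\PGL_2(\Q)$.

Take the wedge of $r$ copies of a finite simplicial complex homotopy equivalent to $X_\alpha$, and let $K$ be its double. The doubles $K_1,\dots,K_r$ of the wedge summands are thick subcomplexes of $K$. Let $\rho_k$ be $\rho_\alpha$ on the $k$-th summand and trivial on the others, and let $\A_k$ be the arrangement of $E_{\rho_k}$ over $K$.

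Each $E_{\rho_k}$ is trivial over the $n$-skeleton, so the first three claims follow as in Theorem \ref{thm:main}. For $l\ne k$, the bundle $E_{\rho_l}$ is trivial over $K_k$, while $E_{\rho_k}$ is not. By Theorem \ref{thm:detect}, $G_k$ and $G_l$ have non-isomorphic pro-$p$ completions for some $p$. The last claim follows.
\end{proof}

Taking the last stage at which two of these towers agree, we obtain the following.

\begin{corollary}
For infinitely many $n$, there are lattice-isomorphic arrangements over $\Q$ whose groups are isomorphic modulo $\G_n$ but not modulo $\G_{n+1}$.
\end{corollary}

\begin{remark}
The same results hold for the complements of the corresponding line arrangements in $\CP^2$. Indeed, $G=\bar G\times\Z$, where the projective group $\bar G$ is the kernel of the linking number with one hyperplane. The isomorphisms of Proposition \ref{prop:iso} respect this kernel. Conversely, an isomorphism between the groups $\bar G$, their nilpotent quotients, or their completions gives one for the groups $G$.
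\end{remark}

\begin{remark}
The arrangements constructed here are very large, and our argument gives no explicit value for the first $m$ at which the towers separate. We do not know whether the corollary holds for every $n\ge3$.
\end{remark}

\end{document}
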